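\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\sn}[2]{\lVert #1\rVert_{[#2]}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title[Linear growth of weak-type constants]
{Linear growth of weak-type constants for maximal functions over convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

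\begin{document}

\begin{abstract}
In every dimension $n$ we construct a symmetric convex body whose centered
maximal operator has weak type $(1,1)$ constant at least $cn$, where $c>0$
is absolute. The bodies are unconditional and uniformly convex, with a
modulus of power type independent of $n$. Conversely, any such modulus
implies an upper bound $Cn$, so the order of growth in this class is
exactly $n$. The upper bound uses an obstacle decomposition carried out
scale by scale. The lower bound comes from a log-concave density whose
dilates have nearly flat periodizations.
\end{abstract}

\maketitle

\section{Introduction}

Maximal functions over convex bodies are a basic test of how the estimates
of harmonic analysis depend on the dimension. For $p>3/2$, their $L^p$
norms are bounded independently of the symmetric body and of the dimension
\cite{Bourgain,Carbery}; see \cite{DGM} for a survey. At $p=1$,
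Stein and Str\"omberg \cite{SteinStromberg} obtained weak-type constants
$O(n\log n)$ for all symmetric convex bodies in $\R^n$ and $O(n)$ for the
Euclidean ball. Their work raised the problem of finding the true order
of growth.

Aldaz \cite{Aldaz} proved that the constants for cubes are unbounded.
Aubrun \cite{Aubrun} gave a quantitative version, and
Iakovlev--Str\"omberg \cite{IakovlevStromberg} reached $cn^{1/4}$, the
largest lower bound for a norm that we know of in the literature. These
papers test the maximal operator on a lattice of point masses.
Naor--Tao \cite{NaorTao} showed that $n\log n$ is the correct order for
Ahlfors--David regular metric spaces. Their examples use quadratic forms
over finite fields and are not normed spaces.

Obstacle problems have recently led to better upper bounds.
Ouyang--Spector--Stockdale \cite{OSS} used partial balayage to obtain a
dimension-free endpoint estimate for the Riesz transform, and
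Spector--Stockdale \cite{SpectorStockdale} used it to prove the bound
$O(\sqrt n\log n)$ for the Euclidean ball. In this method the mass of a
function is spread out under a fixed ceiling, and the set where the
ceiling is reached is discarded. The argument for balls passes through the
heat semigroup and so depends on the Euclidean structure.

We show that the weak-type constant of a norm can be as large as $cn$, and
that this is the exact order for uniformly convex norms with a suitable
fixed modulus. For the upper bound, we spread mass over successively
larger dilates of the body itself. Mass that settles at scale
$\varepsilon r$ contributes only $O(n\varepsilon^{1/q})$ at radii
comparable to $r$, where $q$ is the power type of the modulus. Summing
this gain removes the logarithm.

For the lower bound, we test on the product of a point mass in $\R^m$,
with $m$ proportional to $n$, and a lattice. In the first factor, the
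dilates of a thin shell are disjoint for about $m$ radii $r$, but the
height of the average falls like $r^{-m}$. The lattice factor must restore
this loss up to a constant, on a set carrying a fixed fraction of the mass.
For a product kernel, the logarithm of the height fluctuates by about
$\sqrt n$. We cancel the fluctuation for all radii at once, using
$O(\log\log n)$ blocks of coordinates. Each block corrects the error left
by its predecessors, the losses are summable, and log-concavity is
preserved.

\section{Setting and main results}\label{sec:setting}

\subsection{Maximal operators and uniform convexity}
Let $K\subset\R^n$ be an origin-symmetric convex body with norm
$\norm\cdot_K$. It is \emph{unconditional} if it is invariant under all
changes of sign of the coordinates. Put
\[
 \cA_rf(x)=\frac1{|rK|}\int_{x+rK}f,\qquad
 M_Kf=\sup_{r>0}\cA_r|f|,\qquad
 M_K^{\mathrm{loc}}f=\sup_{1\le r\le2}\cA_r|f|.
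\]
Let $\Theta(K)$ be the least constant such that
\[
 \lambda\,|\{M_Kf>\lambda\}|\le\Theta(K)\norm f_1
 \qquad(f\in L^1(\R^n),\ \lambda>0),
\]
and define $\Theta^{\mathrm{loc}}(K)$ in the same way from
$M_K^{\mathrm{loc}}$. For $f\ge0$ and $r\ge1$, inclusion of balls gives
\begin{equation}\label{eq:micro}
 \cA_rf(x)\le e\,\cA_{r'}f(x')
 \qquad\text{if }\ r+\norm{x-x'}_K\le r'\le r+1/n.
\end{equation}
Using only the radii $1+i/n$, we see that every $K$ satisfies
\begin{equation}\label{eq:trivial}
 \Theta^{\mathrm{loc}}(K)\le e(n+1).
\end{equation}

For $q\ge2$ and $0<\kappa\le1$, we call $K$ \emph{$(q,\kappa)$-convex} if
\begin{equation}\label{eq:modulus}
 \Bigl\|\frac{x+y}2\Bigr\|_K\le1-\kappa\norm{x-y}_K^q
 \qquad(x,y\in K).
\end{equation}
Unit balls of subspaces of $L^p$, $1<p<\infty$, have this property with
$q$ and $\kappa$ depending only on $p$.

\subsection{Linear bounds}
\begin{theorem}[Lower bound]\label{thm:lower}
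There are absolute constants $c,\kappa_0>0$ and $q_0<\infty$ such that, for
every $n\ge1$, some unconditional $(q_0,\kappa_0)$-convex body
$K\subset\R^n$ satisfies
\[
 \Theta(K)\ge\Theta^{\mathrm{loc}}(K)\ge cn.
\]
\end{theorem}

\begin{theorem}[Upper bound]\label{thm:upper}
Every $(q,\kappa)$-convex body $K\subset\R^n$ satisfies
$\Theta(K)\le C(q,\kappa)\,n$.
\end{theorem}

Together with \eqref{eq:trivial}, these give two exact orders of growth.

\begin{corollary}\label{cor:order}
The supremum of $\Theta(K)$ over $(q_0,\kappa_0)$-convex bodies in $\R^n$
lies between $cn$ and $Cn$. So does the supremum of
$\Theta^{\mathrm{loc}}(K)$ over all symmetric convex bodies in $\R^n$.
\end{corollary}

For arbitrary symmetric bodies and all radii, the supremum lies between
$cn$ and $Cn\log n$; we do not close this gap. The proof gives $q_0=1202$,
which we have not tried to optimize.

We use two facts about log-concave functions. Marginals of log-concave
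functions are log-concave \cite{Prekopa}. If $Z$ has a log-concave density
proportional to $e^{-V}$ on $\R^N$, then
\begin{equation}\label{eq:varentropy}
 0\le\E V(Z)-\min V\le N,\qquad \Var V(Z)\le N;
\end{equation}
see \cite{FMW} and the references there.

\section{An obstacle decomposition by scales}\label{sec:obstacle}

The first statement is a version of the filling scheme
\cite{ChaconOrnstein} and of partial balayage, with a limit on the distance
that mass may travel at each stage.

\begin{proposition}[Filling by scales]\label{prop:fill}
Let $0\le f\in L^1(\R^n)$, $\alpha>0$ and $j_0\in\mathbb Z$. There are
nonnegative functions $f_j,g_j$, $j\ge j_0$, and a set $\Omega$ such that
\[
 \sum_jf_j\le f,\qquad \sum_jg_j\le\alpha,\qquad
 |\Omega|\le\norm f_1/\alpha,
\]
\begin{equation}\label{eq:transport}
 \int_Ef_j\le\int_{E+2^jK}g_j\qquad\text{for all compact }E,
\end{equation}
and
\begin{equation}\label{eq:outside}
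 \cA_rf(x)=\sum_{i\le j}\cA_rf_i(x)\qquad(x\notin\Omega,\ r\le2^j).
\end{equation}
\end{proposition}

\begin{proof}
At stage $j$, the remaining mass is $h=f-\sum_{i<j}f_i$ and the remaining
capacity is $b=\alpha-\sum_{i<j}g_i$. Call a function $\pi(x,y)\ge0$
admissible if it vanishes for $\norm{x-y}_K>2^j$ and satisfies
$\int\pi\,dx\le h(y)$ and $\int\pi\,dy\le b(x)$. Choose an admissible
function with at least half the supremal integral, subtract its marginals
from $h$ and $b$, and repeat indefinitely. Let $f_j$ and $g_j$ be the total
amounts subtracted. Then \eqref{eq:transport} holds and
$\norm{f_j}_1=\norm{g_j}_1$.

The integrals of the chosen functions are summable. Hence no function of
positive integral is admissible for the final remainders $h'=h-f_j$ and
$b'=b-g_j$. The function
\[
 |2^jK|^{-1}\min\{b'(x),1\}\min\{h'(y),1\}\one_{\{\norm{x-y}_K\le2^j\}}
\]
is admissible for them, so $b'\cA_{2^j}h'=0$ almost everywhere. Let $\Omega$
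be the union of $\{\sum_jg_j=\alpha\}$ and these countably many exceptional
null sets. Then $\alpha|\Omega|\le\sum_j\norm{g_j}_1\le\norm f_1$. Outside
$\Omega$ we have $b'>0$, so $\cA_rh'=0$ for $r\le2^j$. This is
\eqref{eq:outside}.
\end{proof}

\begin{lemma}[Gain at larger radii]\label{lem:gain}
Let $K$ be $(q,\kappa)$-convex, $n^{-1/2}\le\varepsilon\le1$ and
$\lambda>0$. If $0\le f\in L^1$ satisfies
$\int_Ef\le\lambda|E+\varepsilon K|$ for all compact $E$, then
\[
 \lambda\,|\{M_K^{\mathrm{loc}}f>\lambda\}|
 \le C(q,\kappa)\,n\varepsilon^{1/q}\norm f_1.
\]
\end{lemma}

\begin{proof}
Assume $\lambda=1$. For a functional $\xi$ of dual norm $1$ and $\theta>0$,
let $K_\theta=\{z\in K:\xi(z)\ge\theta\}$. If this cap is nonempty,
\eqref{eq:modulus} gives
$\frac12(K_\theta-K_\theta)\subset(1-\kappa\theta^q)K$. The
Brunn--Minkowski inequality then yields
$|K_\theta|\le e^{-\kappa\theta^qn}|K|$. This is the concentration
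estimate of \cite{GromovMilman}, with the proof of \cite{ABV}.

Take $\theta=4(2\varepsilon/\kappa)^{1/q}\ge2\varepsilon$. For $r\ge1$ we
have $rK_\theta+\varepsilon K\subset(r+\varepsilon)K_{\theta/4}$, and hence
\[
 \frac1{|rK|}\int_{x-rK_\theta}f
 \le e^{n\varepsilon}e^{-\kappa(\theta/4)^qn}\le e^{-\sqrt n}.
\]
Let $Z$ be uniform on $K$ and put $\mathbf j_r(x)=\E[Zf(x-rZ)]$. Splitting
according to whether $\xi(Z)\ge\theta$, and taking the supremum over $\xi$,
we obtain
\begin{equation}\label{eq:flux}
 \norm{\mathbf j_r(x)}_K\le\theta\,\cA_rf(x)+e^{-\sqrt n}.
\end{equation}

Set $r_i=1+i/n$ and $v_i=\cA_{r_i}f$. For $0\le i\le n$, define
\[
 E_i=\{v_i>1/e\},\qquad
 \Phi_i=\max_{i\le l\le n}\bigl(1-n\operatorname{dist}_K(\cdot,E_l)\bigr)_+,
\]
and let $\Phi_{n+1}=0$. By \eqref{eq:micro}, $\Phi_0=1$ on
$\{M_K^{\mathrm{loc}}f>1\}$, and $v_{i+1}\ge e^{-2}$ wherever
$\Phi_i>\Phi_{i+1}$. In particular
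$|\{\Phi_0>0\}|\le e^2(n+1)\norm f_1$. Summation by parts gives
\[
 e^{-2}\int\Phi_0\le\sum_{i=0}^n\int(\Phi_i-\Phi_{i+1})v_{i+1}
 =\int\Phi_0v_0+\sum_{i=0}^n\int\Phi_i(v_{i+1}-v_i).
\]
Since $\int\Phi_i\cA_rf=\int f(y)\,\E\Phi_i(y+rZ)\,dy$, the $i$th term of
the last sum is
\[
 \int_{r_i}^{r_{i+1}}\!\int\nabla\Phi_i\cdot\mathbf j_r\,dx\,dr.
\]
The gradient has dual norm at most $n$ and vanishes almost everywhere on
$\{\Phi_0=0\}$. Thus \eqref{eq:flux} yields
\[
 e^{-2}\int\Phi_0\le\bigl(1+2n\theta+2e^2n(n+1)e^{-\sqrt n}\bigr)\norm f_1.
\]
As $n\varepsilon^{1/q}\ge1$, this proves the lemma.
\end{proof}

\section{A log-concave density with flat periodizations}\label{sec:flat}

Give $\T=\R/2\pi\mathbb Z$ its Haar probability measure, and write
$\widehat g(\xi)=\int g(z)e^{-i\xi z}dz$. Fix
\[
 I=[1,5/4],\qquad D=600,\qquad q_0=2D+2,\qquad \varphi(z)=z^2+z^{q_0}.
\]
For $s\ge1$ and $h\in C^D(I)$, put
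\[
 \sn hs=\max_{0\le l\le D}s^{-l}\norm{h^{(l)}}_{L^\infty(I)}.
\]
These norms decrease in $s$, and $\sn{gh}s\le2^D\sn gs\sn hs$.
Throughout the section, $T$ is a sufficiently large absolute constant.
The constants $c$, $C$ and those implicit in $O(\cdot)$ are absolute and do
not depend on $T$.

\subsection{One-dimensional densities}
For $T\le t\le n^{1/60}$, set
\begin{equation}\label{eq:parameters}
 \begin{gathered}
 \tau=t^{29/30},\qquad \ell=t^{59/60},\qquad \nu=\lceil n/t\rceil,\\
 U=\sqrt n\,t^{-30},\qquad \sigma=t^3U,\qquad \eta=t^{-2}U,\qquad
 a=\sigma/\sqrt{2\nu}.
 \end{gathered}
\end{equation}
Then $U\ge1$, $(\tau/\ell)^D=(\ell/t)^D=t^{-10}$, and $a$ is comparable to
$t^{-53/2}$.

\begin{lemma}[Prescribed mean]\label{lem:density}
Let $\mu\in C^D(I)$ be real with $\sn\mu\tau\le t^2U^2$. There is a smooth
positive even probability density $\gamma$ on $\R$ with the following
properties. Let $Z$ have density $\gamma$, let $\rho_r$ be the density of
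$rZ\bmod2\pi$ on $\T$, and put $\phi(r,z)=\log\rho_r(rz)$.
\begin{enumerate}
\item[(a)] Up to an additive constant, $\log\gamma(z)+\varphi(z/\ell)$ has
$C^2(\R)$ norm $O(at)$.
\item[(b)] $|\partial_r^l\partial_z^i\phi(r,z)|\le Ca(\ell+|z|)^l$ for
$\frac12\le r\le2$, $0\le l\le D+4$ and $0\le i\le2$.
\item[(c)] $\sn{\mu+\nu\,\E\phi(\cdot,Z)-\sigma^2/2}t\le U^2$, and
$\nu\Var\phi(r,Z)=\sigma^2(1+O(t^{-4}))$ for $r\in I$.
\item[(d)] For $r,s\in I$ there is a number $c_{r,s}$ such that
\[
 \E[\phi(s,Z)\mid rZ\bmod2\pi]=c_{r,s}\phi(r,Z)+O(at^{-10}).
\]
\item[(e)] If $\sn h\tau\le1$, there is a function $g$ with
$\E g(Z)^2\le Ct$ and
\[
 \Cov(\phi(r,Z),g(Z))=2ah(r)+O(at^{-9})\qquad(r\in I).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By higher-order reflection and a cutoff, a real $h\in C^D(I)$ extends to an
even function $\widetilde h$ supported in $\{\frac12\le|\xi|\le\frac32\}$,
with $\norm{\widetilde h^{(l)}}_\infty\le C\tau^l\sn h\tau$ for $l\le D$.
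Fix a real even $\psi\in C_c^\infty((-1,1))$ equal to $1$ near $0$. Let
$Rh$ be $\psi(\cdot/\ell)$ times the inverse Fourier transform of
$\widetilde h$. It is real and even, and its $C^2$ and $L^2$ norms are at
most $C\sn h\tau$. Its Fourier transform is the convolution of
$\widetilde h$ with $\frac\ell{2\pi}\widehat\psi(\ell\,\cdot)$, a Schwartz
kernel of integral $1$ whose higher moments vanish. Taylor's formula gives
\begin{equation}\label{eq:approx}
 \sn{\widehat{Rh}-h}\ell\le C(\tau/\ell)^D\sn h\tau=Ct^{-10}\sn h\tau.
\end{equation}

Put $b=(1-2\mu/\sigma^2)^{1/2}$, so that $\sn{b-1}\tau\le Ct^{-4}$. Let
$\gamma_0$ be the probability density proportional to
$e^{-\varphi(z/\ell)}$, and define
\[
 \gamma=\bigl(1-a\widehat{Rb}(0)\bigr)\gamma_0+aRb.
\]
On $[-\ell,\ell]$, the function $1/\gamma_0$ and its first two derivatives
are $O(\ell)$. Thus $\gamma/\gamma_0-1$ has $C^2$ norm $O(a\ell)$, which
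proves positivity and (a). For all $l$ and $M$, the rapid decay of
$\widehat\psi$ and $\widehat{e^{-\varphi}}$ gives
\begin{equation}\label{eq:decay}
 |\widehat\gamma^{(l)}(\xi)|\le
 \begin{cases}
  C_{l,M}\,a\ell^l|\xi|^{-M},&|\xi|\ge\frac12,\\
  C_{l,M}(\ell|\xi|)^{-M},&|\xi|\ge2.
 \end{cases}
\end{equation}
Since $\rho_r(x)=1+2\sum_{k\ge1}\widehat\gamma(kr)\cos kx$, the first bound
proves (b). The second bound and \eqref{eq:approx} give
\[
 \rho_r(x)=1+2ab(r)\cos x+O(at^{-10}),
\]
where the error, as a function of $r$, is bounded in $\sn\cdot t$ uniformly
in $x$. Expanding $\rho\log\rho$ to second order, we find
\[
 \E\phi(r,Z)=\int_\T\rho_r\log\rho_r=a^2b(r)^2+O(a^2t^{-10})
\]
in the same norm. As $\nu a^2b^2=\sigma^2/2-\mu$ and
$\sigma^2t^{-10}=U^2t^{-4}$, this proves the first part of (c). We also have
\begin{equation}\label{eq:phi}
 \phi(r,z)=2ab(r)\cos rz+O(at^{-10})\qquad(r\in I,\ z\in\R).
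\end{equation}
By \eqref{eq:decay}, $\Var(\cos rZ)=\frac12+O(a)$, and the second part of
(c) follows.

Comparison of Fourier coefficients shows that
\[
 \rho_r(x)\,\E[\cos sZ\mid rZ\equiv x]
 =\sum_{k\in\mathbb Z}\widehat\gamma(kr-s)\cos kx
 =\widehat\gamma(r-s)\cos x+O(a),
\]
because $|kr-s|\ge3/4$ for $k\ne1$. Together with \eqref{eq:phi}, this
gives (d). For (e), take $g=R(h/b)/\gamma$. Then $\E g(Z)^2\le C\ell$, and
$\E[g(Z)\cos rZ]=h(r)/b(r)+O(t^{-10})$ by \eqref{eq:approx}. Now use
\eqref{eq:phi} and $\E\phi(r,Z)=O(a^2)$.
\end{proof}

\subsection{A correcting block}
Let $Z_1,\dots,Z_\nu$ be independent with density $\gamma$, and let $u$ be
an independent uniform variable on $[-U,U]$. Let $\Gamma\subset I$ consist
of $\lfloor t\rfloor$ equally spaced points, including both endpoints.
Define
\[
 F(r)=\sum_{i=1}^\nu\bigl(\phi(r,Z_i)-\E\phi(r,Z_i)\bigr),\qquad
 S=\eta^{-1}F|_\Gamma,\qquad A=\mathrm{Id}+\Cov S.
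\]
For a real function $h$ on $I$, put
\begin{equation}\label{eq:weight}
 W_h=(\det A)^{1/2}
 \exp\Bigl(-\frac1{2\eta^2}\sum_{s\in\Gamma}\bigl(h(s)+F(s)-u\bigr)^2\Bigr).
\end{equation}
This weight makes $h+F$ nearly equal to the constant $u$. In the next
statement it is essential that the leading constants in (iii) and (iv) are
reciprocal, since they will be multiplied over many blocks.

\begin{lemma}[One correction]\label{lem:block}
Put $p=\sqrt{2/\pi}\,t^{-3}$ and fix $r\in I$.
\begin{enumerate}
\item[(i)] $\E W_h\le1+C/t$ for every $h$.
\item[(ii)] If $h=h_1+h_2$ with $\sn{h_1}\tau\le2tU$ and
$\sn{h_2}\ell\le t^{-4}$, then, for an absolute constant $C_0$,
\[
 \E\bigl[W_h\,;\ \sn{h+F}t\le(1+C_0/t)U\bigr]\ge1-C/t.
\]
\item[(iii)] Let $X=(rZ_i\bmod2\pi)_{i\le\nu}$. Form $W'_{h'}$ from a copy
of $((Z_i),u)$ that is conditionally independent of it given $X$. Then
$\E[W_hW'_{h'}]\le(1+C/t)/p$ for all $h,h'$.
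\item[(iv)] $\PP(|F(r)-x|\le\beta U)\le(1+C/t)\beta p$ for $x\in\R$ and
$\beta\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma_r^2=\Var F(r)=\sigma^2(1+O(t^{-4}))$. The summands of $F(r)$
are $O(a)$, and $\nu^{-1/2}\le t^{-59/2}$. Since
$p=2U/(\sqrt{2\pi}\,\sigma)$, the Berry--Esseen theorem proves (iv).

\emph{Gaussian approximation.}
Write $|y|_*^2=y\cdot A^{-1}y$. We claim that, uniformly in
$y\in\R^\Gamma$,
\begin{equation}\label{eq:clt}
 \E e^{-|S+y|^2/2}=(\det A)^{-1/2}\bigl(e^{-|y|_*^2/2}+O(t^{-10})\bigr).
\end{equation}
The vector $S$ is a sum of $\nu$ independent centered vectors of length
$O(t^{11/2}\nu^{-1/2})$. Therefore $\tr\Cov S\le Ct^{11}$ and
$\det A\le e^{Ct\log t}$. For $|\xi|\le t$, Taylor expansion gives
\[
 \E e^{i\xi\cdot S}
 =\exp\bigl(-\tfrac12\xi\cdot(\Cov S)\xi+O(t^{39/2}\nu^{-1/2})\bigr),
\]
and the error in the exponent is $O(t^{-10})$. Multiply by
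$e^{i\xi\cdot y}$ and integrate against the standard Gaussian measure in
$\xi$. The region $|\xi|>t$ has measure at most $e^{-ct^2}$, which is less
than $t^{-10}(\det A)^{-1/2}$. This proves \eqref{eq:clt}, and hence (i).
The same proof applies to the pair $(S,S')$ arising in (iii), with its own
covariance matrix.

\emph{Three auxiliary estimates.}
We have $|y|_*\le|y|$, and Cauchy--Schwarz gives
$|\E[SY]|_*\le\norm Y_2$ for a scalar random variable $Y$. If
$\sn h\tau\le1$, choose $g$ as in Lemma~\ref{lem:density}(e) and put
$Y=\sum_i(g(Z_i)-\E g(Z_i))$. Each entry of
$h|_\Gamma-\frac\eta{2a\nu}\E[SY]$ is $O(t^{-9})$, and
$\norm Y_2\le C\sqrt{\nu t}$. Consequently, for all $h\in C^D(I)$,
\begin{equation}\label{eq:shift}
 \bigl|\,h|_\Gamma\bigr|_*\le Ct^{-9/2}\sn h\tau.
\end{equation}

The density of $Z_i/\ell$ is at most $Ce^{-z^{2D+2}}$. By
Lemma~\ref{lem:density}(b), the variables $\ell^{-l}F^{(l)}(s)/\sigma$,
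for $s\in I$ and $l\le D+1$, are thus subgaussian with an absolute constant.
Jensen's inequality and the bound
$\norm g_\infty^2\le C\ell\int_I(g^2+\ell^{-2}g'^2)$ yield
\begin{equation}\label{eq:subgaussian}
 \E\exp\bigl(c\sn F\ell^2/(t\sigma^2)\bigr)\le2.
\end{equation}

Finally, polynomial interpolation at $D$ consecutive points of $\Gamma$
gives a vector $\mathbf e\in\R^\Gamma$, depending on $r$, with
$|\mathbf e|\le C$ and $\mathbf e\cdot\one=1$, such that for $g\in C^D(I)$
\begin{equation}\label{eq:interpolation}
 \begin{gathered}
 \sn gt\le C\bigl(\max_\Gamma|g|+t^{-D}\norm{g^{(D)}}_\infty\bigr),\\
 \bigl|g(r)-\mathbf e\cdot g|_\Gamma\bigr|\le Ct^{-D}\norm{g^{(D)}}_\infty.
 \end{gathered}
\end{equation}

\emph{Proof of} (ii).
Put $y=\eta^{-1}(h-u)|_\Gamma$. By \eqref{eq:shift} and $\eta\ge t^{-2}$,
we have $|y|_*\le Ct^{-3/2}$. Hence $\E W_h\ge1-C/t$ by \eqref{eq:clt}.
The events $|S+y|>t$ and $\sn F\ell>t^2\sigma$ contribute at most
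$e^{Ct\log t-ct^2}$ to this expectation, by \eqref{eq:weight} and
\eqref{eq:subgaussian}. Outside these events, $g=h+F-u$ satisfies
\[
 \max_\Gamma|g|\le t\eta=U/t,\qquad
 t^{-D}\norm{g^{(D)}}_\infty\le t^{-10}\sn{h+F}\ell\le U/t.
\]
Now \eqref{eq:interpolation} and $|u|\le U$ prove (ii).

\emph{Proof of} (iii).
The cross-covariance of $S$ and $S'$ is $B=\Cov(\E[S\mid X])$, and
$A-B\ge\mathrm{Id}$. The variable $G=F(r)/\sigma_r$ is a function of $X$.
With $\bc=\E[SG]$, orthogonal projection onto $G$ gives
$B=\bc\bc^{\mathsf T}+B_1$ with $B_1\ge0$. By Lemma~\ref{lem:density}(d),
\[
 \tr B_1\le Ct\,\nu a^2t^{-20}\eta^{-2}\le Ct^{-9}.
\]
Put $\omega=|\bc|_*^2$. As $A-\bc\bc^{\mathsf T}\ge\mathrm{Id}$, we have
$\omega<1$ and $(1-\omega)^{-1}\le1+|\bc|^2\le Ct^{11}$. The determinant
and inverse formulas for a rank-one perturbation give
\begin{equation}\label{eq:rankone}
 \begin{gathered}
 \det(A+B)\det(A-B)\ge e^{-\tr B_1}(1-\omega^2)(\det A)^2,\\
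 \one\cdot(A-B)^{-1}\one\ge\frac{(\one\cdot A^{-1}\bc)^2}{1-\omega}.
 \end{gathered}
\end{equation}

By \eqref{eq:subgaussian} and \eqref{eq:interpolation},
$\norm{G-(\eta/\sigma_r)\mathbf e\cdot S}_2\le Ct^{-9}$. Therefore
\[
 \bigl|\bc-(\eta/\sigma_r)A\mathbf e\bigr|_*\le Ct^{-5},\qquad
 (\eta/\sigma_r)^2\,\mathbf e\cdot A\mathbf e=1+O(t^{-9}).
\]
Since $\mathbf e\cdot\one=1$ and $|\one|_*\le Ct^{-9/2}$ by
\eqref{eq:shift}, it follows that
\begin{equation}\label{eq:omega}
 \omega=1+O(t^{-5}),\qquad
 \one\cdot A^{-1}\bc=\frac\eta\sigma\bigl(1+O(t^{-4})\bigr).
\end{equation}

Apply \eqref{eq:clt} to $(S,S')$ in the coordinates $(S\pm S')/\sqrt2$,
where the matrix becomes $(A+B)\oplus(A-B)$. Put
$\Delta=\eta^{-1}(h-h'-u+u')|_\Gamma$. Dropping the first of the two
Gaussian factors, we obtain
\[
 \E[W_hW'_{h'}]\le\frac{1+Ct^{-9}}{\sqrt{1-\omega^2}}
 \Bigl(\E e^{-\Delta\cdot(A-B)^{-1}\Delta/4}+Ct^{-10}\Bigr).
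\]
Extend the integral in $u$ to the whole line. This bounds the expectation
on the right by
$\sqrt\pi\,\eta U^{-1}(\one\cdot(A-B)^{-1}\one)^{-1/2}$. By
\eqref{eq:rankone} and \eqref{eq:omega},
\[
 \E[W_hW'_{h'}]
 \le(1+Ct^{-4})\frac{\sqrt\pi\,\sigma}{U\sqrt{1+\omega}}+Ct^{-9/2}
 \le\frac{1+C/t}p.\qedhere
\]
\end{proof}

\subsection{Smoothing the constraint}
To make the weight compatible with log-concavity, we add a small random
function to $F$. Fix $\vartheta\in C_c^\infty((\frac12,2))$ equal to $1$ on
$I$, and expand
\[
 \vartheta(r)\phi(r,z)=\sum_{k\ge1}\phi_k(z)\sin kr\qquad(0\le r\le\pi).
\]
Integration by parts and Lemma~\ref{lem:density}(b) give
\[
 |\phi_k^{(i)}(z)|\le Ca(1+|z|/\ell)^{D+4}(1+k/\ell)^{-D-4}
 \qquad(0\le i\le2).
\]
With $s_k=t^{-6}(1+k/\ell)^{-D-2}$, we therefore have
\begin{equation}\label{eq:force}
 \sum_k\frac{|\phi_k^{(i)}(z)|}{s_k}\le Cat^7(1+|z|/\ell)^{D+4}
 \qquad(0\le i\le2).
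\end{equation}
The second derivative of $\varphi(z/\ell)$ is at least
$ct^{-2}(1+|z|/\ell)^{2D}$, and $at^7=O(t^{-19})$. By
Lemma~\ref{lem:density}(a),
\begin{equation}\label{eq:curvature}
 \frac{d^2}{dz^2}\Bigl(-\log\gamma(z)-\frac12\varphi(z/\ell)\Bigr)
 \ge\sum_k\frac{|\phi_k''(z)|}{s_k}.
\end{equation}
Let $\varepsilon_k$ be independent with density $\frac12e^{-|x|}$, and put
$\Xi(r)=\sum_ks_k\varepsilon_k\sin kr$. The series converges almost surely
in $C^D(I)$, and $\E\sn\Xi\ell\le Ct^{-5}$. Thus
\begin{equation}\label{eq:noise}
 \PP(\sn\Xi\ell>t^{-4})\le C/t.
\end{equation}

\subsection{Combining the blocks}
\begin{proposition}[Flat periodizations]\label{prop:flat}
Let $n\ge T^{121}$. There are integers $m\ge\frac12T^{-120}n$ and $d$ with
$m+d\le n/2$, positive numbers $\Lambda,L_1,\dots,L_d$, and a function
$V_1:\R^d\to\R$, even in each coordinate, with the following properties.
Put $P_1(z)=\sum_i\varphi(z_i/L_i)$.
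\begin{enumerate}
\item[(a)] $V_1-\frac12P_1$ is convex, $V_1-V_1(0)\le C(P_1+d)$, and
$c\le\int e^{-V_1}\le C$.
\item[(b)] For every $r\in I$, the image of $e^{-V_1}dz$ under
$z\mapsto rz\bmod2\pi$ has density at least $\Lambda r^m$ on a subset of
$\T^d$ of measure at least $c/(\Lambda r^m)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $J\ge1$ and $t_0<\dots<t_J$ with
\[
 t_J=n^{1/60},\qquad t_{j-1}=t_j^{29/30},\qquad T\le t_0\le T^2.
\]
A subscript $j$ will refer to the objects above with $t=t_j$. Then
$\tau_j=t_{j-1}$, $U_{j-1}=t_jU_j$ and $U_J=1$. Moreover,
$\sum_j1/t_j\le2/T$ and $\sum_j1/U_j\le2$. Put $m=\lfloor U_0^2\rfloor$
and $d=\sum_{j=1}^J\nu_j$. These integers satisfy the stated bounds.

Start with $\mu_0(r)=-m\log r$, for which $\sn{\mu_0}{t_0}\le U_0^2$.
For $j=1,\dots,J$, apply Lemma~\ref{lem:density} to $\mu_{j-1}$ to obtain
$\gamma_j$ and $\phi_j$. Take $\nu_j$ independent variables $Z_{j,i}$ with
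density $\gamma_j$, and set
\[
 \mu_j=\mu_{j-1}+\nu_j\E\phi_j(\cdot,Z_{j,1})-\sigma_j^2/2.
\]
Part (c) of that lemma gives $\sn{\mu_j}{t_j}\le U_j^2$, which is the
hypothesis for the next step. In particular $|\mu_J|\le1$ on $I$.

Take all the variables $Z_{j,i}$, $u_j$ and $\Xi_j$ independent. Write
$Z=(Z_{j,i})\in\R^d$, and define
\[
 \zeta_j=\sum_{i\le j}(F_i+\Xi_i),\qquad
 w(Z)=\E\Bigl[\,\prod_{j=1}^JW_{j,\,\zeta_{j-1}+\Xi_j}\Bigm|Z\Bigr],
\]
with $\zeta_0=0$, and
\[
 e^{-V_1(z)}=w(z)\prod_{j,i}\gamma_j(z_{j,i}).
\]
Each $\phi_j(r,\cdot)$ is even, so $V_1$ is even in each coordinate.

\emph{Convexity.}
First truncate the sine series of every $F_j$ and $\Xi_j$ after finitely
many terms. The coefficients of $F_j$ are
$F_{j,k}(z)=\sum_i\phi_{j,k}(z_{j,i})$ plus constants. Use the coefficients
$\beta_{j,k}$ of $F_j+\Xi_j$ as variables of integration. Up to a constant
factor, $e^{-V_1+P_1/2}$ is then the integral over $(\beta,u)$ of
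\[
 e^{P_1(z)/2}\prod_{j,i}\gamma_j(z_{j,i})\,
 \exp\Bigl(-\sum_{j,k}\frac{|\beta_{j,k}-F_{j,k}(z)|}{s_{j,k}}\Bigr)
 e^{-Q(\beta,u)}\prod_j\one_{\{|u_j|\le U_j\}},
\]
where $Q$ is a nonnegative quadratic form. Write each absolute value as a
maximum over a sign. For every choice of signs, \eqref{eq:curvature} shows
that the negative logarithm of the resulting integrand is convex in
$(z,\beta,u)$. The maximum is convex as well, so the integral is
log-concave in $z$. The same formula gives
\[
 w(z)\ge w(0)\exp\Bigl(-\sum_{j,k}\frac{|F_{j,k}(z)-F_{j,k}(0)|}{s_{j,k}}\Bigr).
\]
By \eqref{eq:force} and Lemma~\ref{lem:density}(a), this implies
$V_1-V_1(0)\le C(P_1+d)$. Both conclusions survive the removal of the
truncation, since $w$ converges pointwise by bounded convergence.

\emph{Moment estimates.}
Integrating the blocks in the order $J,\dots,1$ and using
Lemma~\ref{lem:block}(i), we get
$\int e^{-V_1}=\E w(Z)\le\prod_j(1+C/t_j)\le C$.

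Fix $r\in I$ and put $X=rZ\bmod2\pi$, $H=\E[w(Z)\mid X]$ and
$p_*=\prod_{j=1}^Jp_j$. Note that $p_*$ does not depend on $r$. The event
\[
 \mathcal E=\Bigl\{\Bigl|\sum_{i\le j}F_i(r)\Bigr|\le(1+C_0/t_j)U_j+1
 \ \text{ for }1\le j\le J\Bigr\}
\]
is determined by $X$. We claim that
\begin{equation}\label{eq:moments}
 \PP(\mathcal E)\le Cp_*,\qquad \E H^2\le C/p_*,\qquad
 \E[H;\mathcal E]\ge1/4.
\end{equation}
The first bound follows from Lemma~\ref{lem:block}(iv), applied block by
block with $\beta=1+C_0/t_j+1/U_j$. For the second, write
$\E H^2=\E[w(Z)w(Z')]$, where $Z'$ is a conditionally independent copy of
$Z$ given $X$. The pairs of blocks are independent for different $j$, and
Lemma~\ref{lem:block}(iii) is uniform in $h,h'$. It can therefore be
applied in the order $J,\dots,1$.

For the third bound, \eqref{eq:noise} shows that with probability at least
$1/2$ we have $\sn{\Xi_j}{\ell_j}\le t_j^{-4}$ for all $j$. Fix such
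$\Xi_j$, and let $\mathcal G_j$ be the event
$\sn{\zeta_j}{t_j}\le(1+C_0/t_j)U_j$. On $\mathcal G_{j-1}$ we have
$\sn{\zeta_{j-1}}{\tau_j}\le2t_jU_j$, so Lemma~\ref{lem:block}(ii) applies
to block $j$. The product of the weights thus has integral at least
$\prod_j(1-C/t_j)\ge1/2$ over $\bigcap_j\mathcal G_j$. This intersection is
contained in $\mathcal E$, because $\sum_j|\Xi_j(r)|\le1$. We have proved
\eqref{eq:moments}, and with it the remaining bound in (a).

By \eqref{eq:moments}, for a small absolute $c$ the event
$\mathcal E'=\mathcal E\cap\{H\ge c/p_*\}$ satisfies
$\E[H;\mathcal E']\ge1/8$. Cauchy--Schwarz then gives
$\PP(\mathcal E')\ge cp_*$. Let $\varrho_r$ be the density of $X$, and put
$L=\sum_{j=1}^J\sigma_j^2/2$. By the definitions of $\phi_j$ and $\mu_j$,
\[
 \log\varrho_r(X)=\sum_{j,i}\phi_j(r,Z_{j,i})
 =L+m\log r+\mu_J(r)+\sum_jF_j(r).
\]
Since $U_J=1$, the density $\varrho_r$ is comparable to $e^Lr^m$ on
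$\mathcal E$. Hence $\mathcal E'$, as a subset of $\T^d$, has measure at
least $cp_*e^{-L}r^{-m}$. The density in (b) is $\varrho_rH$, and on this
set it is at least $ce^Lr^m/p_*$. Take $\Lambda=ce^L/p_*$.
\end{proof}

\section{Proofs of the linear bounds}\label{sec:proofs}

\subsection{The lower bound}
From now on $T$ is fixed and counts as an absolute constant.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For bounded $n$ we may take the Euclidean ball, since
$\Theta^{\mathrm{loc}}(K)\ge1$ for every body. Assume that $n$ is large and
apply Proposition~\ref{prop:flat}.

\emph{Disjoint level sets.}
On $\R^m$ put
\[
 V_0(x)=\tfrac12|x|^2+\tfrac14\bigl||x|^2-m\bigr|,\qquad
 \Sigma=\{m-1\le|x|^2\le m\}.
\]
Under $e^{-V_0}dx$, the variable $s=|x|^2$ has density proportional to
$s^{m/2-1}e^{-s/2}e^{-|s-m|/4}$. The factor $s^{m/2-1}e^{-s/2}$ is
comparable to its maximum on $[m-1,m]$. Thus the probability density
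proportional to $e^{-V_0}$ is at least $c/|\Sigma|$ on $\Sigma$.

Let $N=m+d$ and $V(x,z)=V_0(x)+V_1(z)$, and let $k$ be the probability
density on $\R^N$ proportional to $e^{-V}$. Define
$\pi_r(x,z)=(rx,\,rz\bmod2\pi)$. By Proposition~\ref{prop:flat}, there is
$\lambda=c\Lambda/|\Sigma|$ such that, for every $r\in I$, the image of $k$
under $\pi_r$ has density at least $\lambda$ on a set
\begin{equation}\label{eq:levelsets}
 E_r\subset r\Sigma\times\T^d,\qquad |E_r|\ge c_1/\lambda.
\end{equation}
Here the factors $r^{-m}$ and $r^m$ have cancelled, and $c_1>0$ is
absolute. The set $\mathcal R$ of powers of $1+2/m$ in $I$ has at least
$cm$ elements, and the shells $r\Sigma$, $r\in\mathcal R$, are disjoint.

\emph{The body.}
We realize a substitute for $k$ as a marginal of a convex body, by the
usual lifting; see \cite{AKM}. Put $M=n-N\ge N$ and $\overline V=\int Vk$,
and define the unconditional convex body
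\[
 K=\{(x,z,y)\in\R^m\times\R^d\times\R^M:
        V(x,z)+|y|^2\le\overline V+M/2\}.
\]
The marginal $k_K$ on $\R^N$ of its uniform probability measure is
proportional to $(1-2(V-\overline V)/M)_+^{M/2}$. This function is at most
$e^{\overline V-V}$ everywhere. Put $b=2/\sqrt{c_1}$ and
$\mathcal T=\{|V-\overline V|\le b\sqrt N\}$. For large $n$, the same
function is at least $e^{-2b^2}e^{\overline V-V}$ on $\mathcal T$. Hence
\[
 k_K\ge e^{-2b^2}k\one_{\mathcal T},\qquad
 \int_{\mathcal T^c}k\le c_1/4,
\]
where the second inequality follows from \eqref{eq:varentropy}. The image
of $k\one_{\mathcal T^c}$ under $\pi_r$ has density above $\lambda/2$ on a
set of measure at most $c_1/(2\lambda)$. By \eqref{eq:levelsets}, the
density $v_r$ of the image of $k_K$ exceeds $c\lambda$ on a subset of $E_r$
of measure at least $c_1/(2\lambda)$. Therefore, in $\R^m\times\T^d$,
\begin{equation}\label{eq:quotient}
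 \lambda\,\Bigl|\Bigl\{\max_{r\in\mathcal R}v_r>c\lambda\Bigr\}\Bigr|\ge cm.
\end{equation}

Consider the measure
\[
 \mathfrak m=\delta_0\otimes
 \Bigl((2\pi)^d\sum_{z\in2\pi\mathbb Z^d}\delta_z\Bigr)\otimes dy
\]
on $\R^n$. It satisfies $\cA_r\mathfrak m(x,z,y)=v_r(x,z\bmod2\pi)$.
Restrict it to $[-R,R]^n$. The restriction has mass
$(1+o(1))(2R)^{d+M}$ as $R\to\infty$, and its averages for $r\in I$ agree
with those of $\mathfrak m$ on $[-R+R_0,R-R_0]^n$, where $R_0$ depends only
on $K$. For the finite set $\mathcal R$, the weak-type inequality extends to
finite measures by mollification, since each average converges in $L^1$.
Letting $R\to\infty$ and using \eqref{eq:quotient}, we obtain
$\Theta^{\mathrm{loc}}(K)\ge cm\ge c'n$.

\emph{Uniform convexity.}
For $\xi=(x,z,y)$, put
\[
 \Psi(\xi)=V(x,z)-V(0,0)+|y|^2,\qquad P(\xi)=|x|^2+P_1(z)+|y|^2.
\]
Then $K=\{\Psi\le h\}$, where $n/4\le h\le n$ by \eqref{eq:varentropy}.
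The function $\Psi-\frac14P$ is convex and even and vanishes at $0$. With
Proposition~\ref{prop:flat}(a), this gives
\[
 \tfrac14P\le\Psi\le C(P+n).
\]
By convexity of $\Psi$, the condition $P(\xi)\le n$ implies
$\norm\xi_K\le C$. Since $P(s\xi)\le s^{q_0}P(\xi)$ for $s\ge1$, it follows
that $P(\xi)\ge cn\norm\xi_K^{q_0}$ on $K$.

Let $\xi_1,\xi_2\in K$ have midpoint $\xi$. As $P$ is a positive combination
of even powers of the coordinates,
\[
 \tfrac12\bigl(P(\xi_1)+P(\xi_2)\bigr)
 \ge P(\xi)+P\bigl(\tfrac12(\xi_1-\xi_2)\bigr).
\]
Convexity of $\Psi-\frac14P$ now gives
$\Psi(\xi)\le h-cn\norm{\xi_1-\xi_2}_K^{q_0}$. Also $P(\xi)\le4n$, so
$\Psi(2\xi)\le Cn$. For $s=c'\norm{\xi_1-\xi_2}_K^{q_0}$ with $c'$ small
enough, we have $s\le1$ and
\[
 \Psi((1+s)\xi)\le\Psi(\xi)+s\Psi(2\xi)\le h.
\]
Thus $\norm\xi_K\le1-s/2$, which is \eqref{eq:modulus} with exponent $q_0$
and an absolute constant $\kappa_0$.
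\end{proof}

\subsection{The upper bound}
\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix $0\le f\in L^1$, $\lambda>0$ and $j_0\in\mathbb Z$. Put
\[
 c_q=\tfrac14\bigl(1-2^{-1/(4q)}\bigr),\qquad
 \lambda_s=c_q2^{-s/(4q)}\lambda,\qquad \alpha=\frac{c_q\lambda}{2n},
\]
so that $e\alpha+\sum_{s\ge0}\lambda_s\le\lambda$. Apply
Proposition~\ref{prop:fill} at height $\alpha$, and set $f_j=0$ for
$j<j_0$.

Let $k\ge j_0$ and $2^k\le r\le2^{k+1}$. Outside $\Omega$,
\eqref{eq:outside} gives $\cA_rf=\sum_{s\ge0}\cA_rf_{k+1-s}$. If
$2^s\ge2n$, then $2^{k+1-s}\le r/n$. By \eqref{eq:transport}, these terms
together are at most $(1+1/n)^n\alpha\le e\alpha$.

If $2^s<2n$, then $\alpha\le\lambda_s$, and
\[
 \Bigl|\Bigl\{\sup_{2^k\le r\le2^{k+1}}\cA_rf_{k+1-s}>\lambda_s\Bigr\}\Bigr|
 \le C(q,\kappa)\,n\,2^{-s/(2q)}\frac{\norm{f_{k+1-s}}_1}{\lambda_s}.
\]
After dilation by $2^k$, this is \eqref{eq:trivial} for $s=0$. For $s\ge1$
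it is Lemma~\ref{lem:gain} with $\varepsilon=2^{(1-s)/2}$, whose hypothesis
follows from \eqref{eq:transport}. Summing over $k$ and $s$, and using
$\sum_j\norm{f_j}_1\le\norm f_1$, we find
\[
 \Bigl|\Bigl\{\sup_{r\ge2^{j_0}}\cA_rf>\lambda\Bigr\}\Bigr|
 \le\frac{\norm f_1}\alpha
   +C(q,\kappa)\frac{n\norm f_1}\lambda\sum_{s\ge0}2^{-s/(4q)}
 \le C'(q,\kappa)\frac{n\norm f_1}\lambda.
\]
Letting $j_0\to-\infty$ completes the proof.
\end{proof}

\end{document}
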